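\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\h}{\mathfrak h}
\newcommand{\rc}{{\rho_{\rm c}}}
\newcommand{\ol}{\overline}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title{Asymptotic fluctuations of TASEP with a slow bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the current fluctuations of TASEP with one bond of rate $r<1$, for step and two-sided Bernoulli initial conditions.
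This gives the Pr\"ahofer--Spohn phase diagram for the slow bond model at every $r\in(0,1)$.
The defect enters through a critical density and through one further constant $\beta(r)$.
For the step initial condition the fluctuations are Gaussian on the two plateaus and GUE Tracy--Widom in the two rarefaction fans.
At the inner edges of the fans they are given by two correlated maxima of an Airy process plus a Brownian motion.
The edge law differs from the Baik--Ben Arous--P\'ech\'e law $F_{\rm GOE}^2$ for all $r\le1/6$ and for all other $r$ outside a discrete set, and a continuum of laws occurs as $r$ varies.
\end{abstract}

\section{Introduction}

In the totally asymmetric simple exclusion process (TASEP), particles on $\Z$ jump one step to the right at rate one if the target site is empty.
For the step initial condition its current has GUE Tracy--Widom fluctuations~\cite{Joh00}.
Pr\"ahofer and Spohn~\cite{PS02} proposed a complete diagram of limit laws for Bernoulli initial conditions with two different densities on the two half-lines.
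It consists of Gaussian laws, $F_{\rm GUE}$ inside a rarefaction fan, $F_{\rm GOE}^2$ at the edges of the fan and the Baik--Rains law~\cite{BR00} along the characteristic of the stationary process.
After the stationary cases~\cite{FF94,FS06}, the diagram was proved in~\cite{BC11} and extended to several points in~\cite{CFP10}.

Janowsky and Lebowitz~\cite{JL92,JL94} lowered the rate of a single bond to $r<1$.
No exact solution of this model is known.
Its hydrodynamic limit was found by Sepp\"al\"ainen~\cite{Sep01} in terms of the maximal current through the bond.
Whether this current is below $1/4$ for every $r<1$ was disputed~\cite{HTN03,CLST13} until Basu, Sidoravicius and Sly~\cite{BSiS14} proved that it is.
Invariant measures were constructed by Basu, Sarkar and Sly~\cite{BSaS17}, and the transition at $r=1$ is of infinite order~\cite{SSZ21}.

Much less is known about the fluctuations around the hydrodynamic limit.
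The pinning of geodesics in~\cite{BSiS14,BSaS17} leads to a central limit theorem for the current through the slow bond itself under the step initial condition, and we claim no novelty for that case.
To our knowledge the rest of the diagram has remained open.
Solvable perturbations suggest an answer.
One slow particle produces a Baik--Ben Arous--P\'ech\'e transition with critical law $F_{\rm GOE}^2$~\cite{BBP05,Bai06}.
Transitions away from the boundary of half-space models are studied in~\cite{Zha26}.

We find the diagram of the slow bond model for every $r\in(0,1)$ in Theorem~\ref{thm:main}.
If the incoming density is below a critical value $\rc$, the bond does not affect the limit laws on its right.
Above $\rc$ it replaces the Brownian motion of the initial condition by an independent one multiplied by a constant $\beta$.
At $\rc$ the two Brownian motions are combined by a last passage operation.
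Theorem~\ref{thm:beta} shows that $\beta\ne1$ apart from a discrete, possibly empty, set of rates.
Hence the critical law of the solvable models does not carry over.

The proof uses last passage percolation with a reinforced diagonal.
We show that the diagonal carries cut points with exponentially decaying gaps.
The passage times to the diagonal then act as an initial condition for the homogeneous model, to which we apply the convergence to the directed landscape~\cite{DOV22,DV21}.
The inequality $\beta<1$ for small $r$ follows from the Poincar\'e inequality of the exponential distribution.

Several ideas come from earlier work.
The picture that the bond sends the same noise in both directions goes back to~\cite{JL92}, see also~\cite{HTN03}.
Diffusive behaviour is derived from pinning in~\cite{BSaS17} and, in a half-space, in~\cite{Gin24}.
The transport of diffusive fluctuations by a variational formula is the method of~\cite{Sep02}.
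On the scale $t^{1/3}$ we follow the approach of~\cite{CLW16} and of Chhita, Ferrari and Spohn~\cite{CFS18}, who obtained two-sided analogues of our edge laws by varying the initial condition of the homogeneous TASEP.

Section~\ref{s:results} contains the model and the results, and Section~\ref{s:lpp} the last passage representation.
We prove the limits on the scale $t^{1/2}$ in Section~\ref{s:diff} and those on the scale $t^{1/3}$ in Section~\ref{s:kpz}.
The analysis of the diagonal and of the constant $\beta$ is left to Section~\ref{s:cut}.

\section{Model and main results}\label{s:results}

Fix $r\in(0,1)$.
We consider TASEP in which jumps from $0$ to $1$ have rate $r$ and all other jumps have rate $1$.
For $\theta\in(0,1)$ let
\[
\chi_\theta=\theta(1-\theta),\qquad v_\theta=1-2\theta,\qquad f_\theta(\xi)=\chi_\theta-\theta\xi,
\]
and for $\theta<1/2$ let $\sigma_\theta=\sqrt{v_\theta}/\chi_\theta$.

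Let $\mathcal T_n$ be the time of the $n$th jump across the slow bond under the step initial condition.
By Theorem 2 of~\cite{BSiS14},
\begin{equation}\label{mu}
\mu=\lim_{n\to\infty}\frac{\E\mathcal T_n}n>4.
\end{equation}
We define $\rc\in(0,1/2)$, $\sigma_*$ and $\beta$ by
\begin{equation}\label{defbeta}
\chi_\rc=\frac1\mu,\qquad\sigma_*^2=\lim_{n\to\infty}\frac{\Var\mathcal T_n}n,\qquad\beta=\frac{\sigma_*}{\sigma_\rc}.
\end{equation}
The limit exists by Proposition~\ref{prop:diag}.

\subsection{Two-sided Bernoulli initial condition}

At time $0$ the sites are occupied independently, with probability $\rho_-\in(0,1]$ on $\Z_{\le0}$ and $\rho_+\in[0,1)$ on $\Z_{\ge1}$.
For $y\ge0$, let $N_t(y)$ be the number of particles which start in $\Z_{\le0}$ and are to the right of $y$ at time $t$.
Let $N_t'(y)$ be the number of holes which start in $\Z_{\ge1}$ and are in $\Z_{\le-y}$ at time $t$.
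Particle--hole symmetry exchanges $N$ with $N'$ and $(\rho_-,\rho_+)$ with $(1-\rho_+,1-\rho_-)$, so it suffices to describe $N$.
We take $y\approx\xi t$ with $0\le\xi<1-\rho_+$.
The upper bound is the speed of the particles starting on the right, which never feel the bond.

Put
\[
\lambda=\min\{\rho_-,\rc\},\qquad\xi_-=1-\lambda-\max\{\lambda,\rho_+\},\qquad\xi_+=1-\rho_+-\min\{\lambda,\rho_+\}.
\]
To the right of the bond the macroscopic density is $\lambda$ for $\xi<\xi_-$ and $\rho_+$ for $\xi>\xi_+$.
These regions are separated by a shock if $\lambda<\rho_+$ and by a fan if $\lambda>\rho_+$.

Let $B_-,B_0,B_+$ be standard Brownian motions and let $\cL$ be the directed landscape~\cite{DOV22}, all independent.
For $a\ge0$ define
\begin{equation}\label{defW}
W(a)=\begin{cases}
B_-(a)&\text{if }\rho_-<\rc,\\
\max_{0\le b\le a}\big\{B_-(b)+\beta(B_0(a)-B_0(b))\big\}&\text{if }\rho_-=\rc,\\
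\beta B_0(a)&\text{if }\rho_->\rc.
\end{cases}
\end{equation}
Let $W'$ be given by the same formula with $1-\rho_+$ and $B_+$ in place of $\rho_-$ and $B_-$.
The rescaled currents are
\begin{equation}\label{rescaled}
\zeta_t^\theta=\frac{f_\theta(\xi)t-N_t(\lfloor\xi t\rfloor)}{t^{1/2}},\qquad
H_t^\theta(u)=\frac{\chi_\theta t-\theta y_u-N_t(y_u)}{\chi_\theta^{2/3}t^{1/3}},
\end{equation}
where $y_u=\lfloor v_\theta t+2\chi_\theta^{1/3}ut^{2/3}\rfloor$.

\begin{theorem}\label{thm:main}
Let $r\in(0,1)$ and $0\le\xi<1-\rho_+$.
The following limits hold in distribution as $t\to\infty$.
\begin{enumerate}
\item If $\xi<\xi_-$, then $\zeta_t^\lambda\to Z_-:=\sqrt{\chi_\lambda}\,W(v_\lambda-\xi)$.
\item If $\xi>\max\{\xi_+,0\}$, then $\zeta_t^{\rho_+}\to Z_+:=\sqrt{\chi_{\rho_+}}\,B_+(\xi-v_{\rho_+})$.
\item If $\lambda<\rho_+$ and $\xi=\xi_-=\xi_+>0$, then $\zeta_t^\lambda\to\max\{Z_-,Z_+\}$.

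If $\rho_-=1-\rho_+\le\rc$ and $\xi=0$, then $\zeta_t^\lambda\to\sqrt{\chi_\lambda}\max\{W(v_\lambda),W'(v_\lambda)\}$.
\item Let $\rho_+\le\lambda$, $\xi_-\le\xi\le\xi_+$ and $\theta=(1-\xi)/2$. In the sense of finite dimensional distributions in $u$,
\begin{equation}\label{kpzlimit}
H_t^\theta(u)\to\sup_{a\in\R}\big\{\h_0(a)+\cL(a,0;u,1)\big\}.
\end{equation}
Here $\h_0(0)=0$, and for $a>0$
\[
\h_0(-a)=\begin{cases}\sqrt2\,W(a)&\text{if }\theta=\lambda,\\-\infty&\text{if }\theta<\lambda,\end{cases}\qquad
\h_0(a)=\begin{cases}\sqrt2\,B_+(a)&\text{if }\theta=\rho_+,\\-\infty&\text{if }\theta>\rho_+.\end{cases}
\]
\end{enumerate}
\end{theorem}

These cases cover every $\xi\in(0,1-\rho_+)$.
At $\xi=0$ we have $N_t(0)=N_t'(0)$.
Part 1 or its particle--hole image then applies unless $\rho_-=1-\rho_+\le\rc$, which is in part 3.

\subsection{Step initial condition}

Let $\A$ and $\A'$ be Airy$_2$ processes, independent of each other and of $B_0$.
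For $b\ge0$ put
\begin{equation}\label{defFb}
\h_b=\sup_{a\ge0}\big\{\sqrt2\,bB_0(a)+\A(a)-a^2\big\},\qquad F_b(x)=\P(\h_b\le x).
\end{equation}
Define $\h_b'$ in the same way with $\A'$ and the same $B_0$.
It is known that $F_1=F_{\rm GOE}^2$, see~\cite{BC11,CLW16}.
A prime on $\zeta_t$ or $H_t$ means that $N$ is replaced by $N'$.

\begin{corollary}\label{cor:step}
Let $r\in(0,1)$ and $(\rho_-,\rho_+)=(1,0)$.
\begin{enumerate}
\item If $0\le\xi<v_\rc$ and $\theta=\rc$, then $(\zeta_t,\zeta_t')\to(Z,Z)$ in distribution, where $Z$ is centered Gaussian with variance $\beta^2\chi_\rc(v_\rc-\xi)$.
\item If $\theta=\rc$, then $(H_t(0),H_t'(0))\to(\h_\beta,\h_\beta')$ in distribution, and $\Cov(\h_\beta,\h_\beta')>0$.
\item If $0<\theta<\rc$, then $\P(H_t^\theta(0)\le x)\to F_{\rm GUE}(x)$ for all $x\in\R$.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:beta}
\begin{enumerate}
\item We have $\beta\ge(1-2\rc)^{3/2}>0$ for all $r\in(0,1)$, and $\beta<1$ for $r\le1/6$.
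\item The function $r\mapsto\beta(r)$ is continuous and tends to $1$ as $r\to0$. The set $\{r:\beta(r)=1\}$ has no accumulation point in $[0,1)$.
\item The mean of $F_b$ is strictly increasing in $b\ge0$.
\end{enumerate}
Consequently $F_\beta\ne F_{\rm GOE}^2$ outside a discrete set of rates, and a continuum of different laws $F_\beta$ occurs.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Take $\rho_-=\rho_+=\rho$. For $\rho<\rc$ the limit along the characteristic is still the Baik--Rains law.
At $\rho=\rc$, where phase separation sets in, the limit of $\zeta_t^\lambda$ at the bond is a multiple of $W(1)$, which has the positive mean $\sqrt{2(1+\beta^2)/\pi}$.
\item We have no closed formula for $\rc$ or $\beta$.
We expect $\beta<1$ for every $r<1$, but we prove it only for $r\le1/6$.
Theorem~\ref{thm:main} and Corollary~\ref{cor:step} hold without any exception.
\end{enumerate}
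\end{remarks}

\section{Last passage representation}\label{s:lpp}

Let $e_p$, $p\in\Z^2$, be independent exponential variables of mean one.
The weight of an up-right path is the sum of the weights of its vertices except the first.
Let $L(p,q)$ be the maximal weight of a path from $p$ to $q$, and $-\infty$ if there is none.
Define $G(p,q)$ in the same way from the weights $w_p$, where $w_p=e_p/r$ on the diagonal and $w_p=e_p$ elsewhere.
We write
\[
\mathbf k=(k,k),\qquad G_{l,k}=G(\mathbf l,\mathbf k),\qquad\ol G_k=G_{0,k}-\mu k.
\]
Then $\mathcal T_{n+1}$ has the law of $w_{\mathbf0}+G_{0,n}$.
For $z\in\Z_{\ge0}^2$, let $\tau(z)$ be the passage time from $\mathbf0$ to $z$ for the weights $w_p$, multiplied by $1/(1-\rho_+)$ on the horizontal axis and by $1/\rho_-$ on the vertical axis.

Under the basic coupling, changing two sites of the initial condition changes $N_t$ and $N_t'$ by at most $2$.
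We therefore assume that initially site $0$ is empty and site $1$ is occupied.
Label the holes $0,1,\dots$ to the right starting from site $0$, and the particles $0,1,\dots$ to the left starting from site $1$.
Hole $i$ and particle $j$ are exchanged across the bond $(i-j,i-j+1)$.
Particle $0$ and hole $0$ never use the slow bond.
By Burke's theorem they jump as independent Poisson processes of rates $1-\rho_+$ and $\rho_-$.
As in~\cite{PS02,BCS06}, the exchange times are thus the $\tau(i,j)$, and for $n\ge1$ and $y\ge0$
\begin{equation}\label{inversion}
\{N_t(y)<n\}=\{\tau(n+y,n)>t\},\qquad\{N_t'(y)<n\}=\{\tau(n,n+y)>t\}.
\end{equation}

For a sequence $S$ attached to a direction $d$ we put
\[
S^*(z)=\max_{k\ge0}\{S_k+L(kd,z)\}.
\]
We use the sequences $U_k=\tau(k,0)$, $V_k=\tau(0,k)$ and $R_k=\tau(k,k)$, with directions $(1,0)$, $(0,1)$ and $(1,1)$.
The first two are random walks, and $\ol U,\ol V$ denote their centered versions.

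All modified weights are at least $e_p$.
Splitting a path at its last vertex on the diagonal or on the horizontal axis therefore gives
\begin{equation}\label{lastexit}
\tau(z)=\max\{R^*(z),U^*(z)\}\qquad\text{if }z_1\ge z_2.
\end{equation}
Let $R^V_k=\max_{0\le l\le k}\{V^*(\mathbf l)+G_{l,k}\}$ and define $R^U_k$ likewise.
Splitting a path at its first return to the diagonal gives
\begin{equation}\label{firsthit}
0\le R_k-\max\{R_k^U,R_k^V\}\le\max_{0\le l\le k}w_{\mathbf l}.
\end{equation}

The next proposition describes the reinforced diagonal. It is proved in Section~\ref{s:cut}.
Convergence of processes is in distribution for the topology of locally uniform convergence, and $\|\cdot\|_q$ is the $L^q$ norm.

\begin{proposition}\label{prop:diag}
The limit $\sigma_*^2=\lim n^{-1}\Var G_{0,n}$ exists, and $n^{-1/2}\ol G_{\lfloor n\,\cdot\rfloor}\to\sigma_*B_0$. Moreover,
\begin{equation}\label{diagbounds}
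\Big\|\max_{k\le n}|\ol G_k|\Big\|_4\le Cn^{1/2},\qquad
\Big\|\max_{0\le l\le k\le n}|G_{0,k}-G_{0,l}-G_{l,k}|\Big\|_4\le Cn^{1/4}.
\end{equation}
\end{proposition}

We now collect the known facts about $L$ that we use. For $\theta\in(0,1)$ let
\[
\ell_\theta(p)=\frac{p_1}{1-\theta}+\frac{p_2}\theta,\qquad
D_\theta(p)=\partial_\theta\ell_\theta(p)=\frac{p_1}{(1-\theta)^2}-\frac{p_2}{\theta^2},\qquad
c_\theta=\big((1-\theta)^2,\theta^2\big).
\]
Then $\ell_\theta(c_\theta)=1$, $D_\theta(c_\theta)=0$ and $\ell_\theta(1,1)=1/\chi_\theta$.
Put $\ol L_\theta(p,q)=L(p,q)-\ell_\theta(q-p)$.
Let $p_t(a,s)$ be the integer part of the point $p\in\R^2$ determined by
\begin{equation}\label{coordinates}
\ell_\theta(p)=st,\qquad p_1-p_2=v_\theta st+2\chi_\theta^{1/3}at^{2/3}.
\end{equation}

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item {\rm(\cite{Rai00,EJS23})} For $0<\theta_1<\theta_2<1$ and $p\in\Z_{\ge0}^2$,
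\[
\log\E e^{(\theta_2-\theta_1)L(\mathbf0,p)}\le\int_{\theta_1}^{\theta_2}\ell_\theta(p)\,\mathrm d\theta.
\]
\item {\rm(\cite{LR10})} Fix $\theta$. For $T\ge0$ and $p\in\Z_{\ge0}^2$ within distance $2$ of $Tc_\theta$,
\[
\P\big(\ol L_\theta(\mathbf0,p)<-x(1+T)^{1/3}\big)\le Ce^{-cx},\qquad x\ge0.
\]
\item {\rm(\cite{DV21})} Fix $\theta$. Uniformly on compact subsets of $\{s<s'\}$, in distribution,
\[
\cL_t(a,s;a',s'):=(\chi_\theta/t)^{1/3}\,\ol L_\theta\big(p_t(a,s),p_t(a',s')\big)\to\cL(a,s;a',s').
\]
\end{enumerate}
\end{theorem}

Part 1 is an identity if the weights on the two axes are increased to exponentials of rates $1-\theta_1$ and $\theta_2$.
In~\cite{DV21} another transversal direction is used.
This shifts $s$ and $s'$ by $O(t^{-1/3})$, which does not affect the limit.
We also use that $\cL$ is continuous, that it satisfies the metric composition law, and that $a\mapsto\cL(-a,0;0,1)+a^2$ is an Airy$_2$ process~\cite{DOV22}.

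Fix $\theta$ and $M$.
Apply part 1 on $[\theta,\theta+t^{-1/3}]$ if $D_\theta(p)\le0$ and on $[\theta-t^{-1/3},\theta]$ otherwise.
Taylor expansion gives, for large $t$ and $p\in[0,Mt]^2$,
\begin{equation}\label{mgf}
\log\E\exp\big(t^{-1/3}\ol L_\theta(\mathbf0,p)\big)\le C-\tfrac12t^{-2/3}|D_\theta(p)|.
\end{equation}
Let $\Xi_t^\theta\ge0$ be the maximum of $\ol L_\theta(p,q)+\frac12t^{-1/3}|D_\theta(q-p)|$ over lattice points $p\le q$ in $[0,Mt]^2$.
By \eqref{mgf} we have $\E\exp(t^{-1/3}\Xi_t^\theta)\le Ct^4$, hence
\begin{equation}\label{Xi}
\|\Xi_t^\theta\|_4\le Ct^{1/3}\log t.
\end{equation}
For every sequence $S$ and $z\in[0,Mt]^2$,
\begin{equation}\label{crude}
S^*(z)\le\ell_\theta(z)+\max_{k\le Mt}\{S_k-k\ell_\theta(d)\}+\Xi_t^\theta.
\end{equation}

\section{Asymptotics on the diffusive scale}\label{s:diff}

We write $o_\P$ and $O_\P$ for orders of magnitude in probability.
The first lemma does not require $S$ to be independent of $L$.

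\begin{lemma}\label{lemma:transport}
Let $D_\theta(d)\ne0$ and $\ol S_k=S_k-k\ell_\theta(d)$.
Suppose that $t^{-1/2}\ol S_{\lfloor t\,\cdot\rfloor}$ converges to a continuous process.
Then, uniformly over lattice points $z=Tc_\theta+k_0d$ with $T,k_0\in[0,Mt]$,
\[
S^*(z)=\ell_\theta(z)+\ol S_{\lfloor k_0\rfloor}+o_\P(t^{1/2}).
\]
\end{lemma}

\begin{proof}
We have $S^*(z)-\ell_\theta(z)=\max_k\{\ol S_k+\ol L_\theta(kd,z)\}$, where only $k=O(t)$ contribute.
After enlarging $M$ in the definition of $\Xi_t^\theta$,
\[
\ol L_\theta(kd,z)\le\Xi_t^\theta-c|k-k_0|t^{-1/3}.
\]
By \eqref{Xi}, with probability tending to one all terms with $|k-k_0|\ge t^{9/10}$ are below $-c't^{17/30}$.
The other terms are at most $\ol S_{\lfloor k_0\rfloor}+o_\P(t^{1/2})$, since the limit of $\ol S$ is continuous.
This proves the upper bound.

For the lower bound take $k=\lfloor k_0\rfloor$.
By Theorem~\ref{thm:known}(2) and a union bound, $\ol L_\theta(kd,z)\ge-t^{2/5}$ for all $z$ under consideration with probability tending to one.
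\end{proof}

\subsection{Passage times to the diagonal}

Let $\lambda_0=\min\{\lambda,1-\rho_+\}$ and $\ol R_k=R_k-k/\chi_{\lambda_0}$.

\begin{proposition}\label{prop:R}
We have $\|\max_{k\le t}\ol R_k\|_4\le Ct^{1/2}$.
If $\lambda+\rho_+<1$, then
\begin{equation}\label{Rlimit}
t^{-1/2}\big(\ol R_{\lfloor t\,\cdot\rfloor},\ol U_{\lfloor t\,\cdot\rfloor}\big)\to\big(\sigma_\lambda W,\ B_+/(1-\rho_+)\big).
\end{equation}
If $\rho_-=1-\rho_+\le\rc$, then $t^{-1/2}\ol R_{\lfloor t\,\cdot\rfloor}\to\sigma_\lambda\max\{W,W'\}$.
\end{proposition}

\begin{proof}
The steps of $U$ and $V$ have means at most $1/\lambda_0$.
Apply \eqref{crude} to $V$ with $\theta=\lambda_0$ and to $U$ with $\theta=1-\lambda_0$.
It follows that $V^*(\mathbf l)$ and $U^*(\mathbf l)$ are at most $l/\chi_{\lambda_0}$ plus a variable with $L^4$ norm $O(t^{1/2})$, simultaneously for $l\le t$.
Since $\mu\le1/\chi_{\lambda_0}$, the moment bound follows from \eqref{firsthit} and \eqref{diagbounds}.

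The variables $G_{1,k}$ do not depend on the weights on the axes.
By Proposition~\ref{prop:diag}, the diffusively rescaled $\ol U$, $\ol V$ and $\ol G$ thus converge jointly to independent Brownian motions.

Suppose first that $\rho_-<1/2$.
Then $\mathbf l=Tc_{\rho_-}+\kappa l\,(0,1)$ with $T=l/(1-\rho_-)^2$ and $\kappa=v_{\rho_-}/(1-\rho_-)^2$.
Lemma~\ref{lemma:transport} and \eqref{diagbounds} give, uniformly in $k\le Mt$,
\begin{equation}\label{RV}
R_k^V=\max_{0\le l\le k}\Big\{\frac l{\chi_{\rho_-}}+\frac{k-l}{\chi_\rc}+\ol V_{\lfloor\kappa l\rfloor}+\ol G_k-\ol G_l\Big\}+o_\P(t^{1/2}).
\end{equation}
The walk $l\mapsto\ol V_{\lfloor\kappa l\rfloor}$ has variance $\kappa/\rho_-^2=\sigma_{\rho_-}^2$ per unit of $l$, and we call its limit $\sigma_{\rho_-}B_-$.
Recall that $\sigma_*=\beta\sigma_\rc$.

The linear part of \eqref{RV} forces $l=k-O_\P(t^{1/2})$ if $\rho_-<\rc$ and $l=O_\P(t^{1/2})$ if $\rho_->\rc$.
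It does not depend on $l$ if $\rho_-=\rc$.
In all three cases
\begin{equation}\label{RVlimit}
t^{-1/2}\big(R^V_{\lfloor ta\rfloor}-ta/\chi_\lambda\big)\to\sigma_\lambda W(a)
\end{equation}
as a process in $a$.
If $\rho_-\ge1/2$, then $R_k^V$ lies between $G_{0,k}$ and its value for some $\rho_-\in(\rc,1/2)$, so \eqref{RVlimit} holds again.

By symmetry $R^U$ has the same type of limit, with $\lambda'=\min\{1-\rho_+,\rc\}$ in place of $\lambda$, with the same $B_0$, and with a Brownian motion built from $\ol U$ in place of $B_-$.
By \eqref{firsthit} this proves the last assertion.

Finally let $\lambda+\rho_+<1$.
Then either $\lambda'>\lambda$, or $\lambda'=\lambda=\rc<1-\rho_+$.
In the first case $R^U$ has a strictly smaller slope than $R^V$.
In the second case its limit is $\sigma_\rc\beta B_0\le\sigma_\rc W$.
In both cases $R_k=R_k^V+o_\P(t^{1/2})$ uniformly in $k\le Mt$, which proves \eqref{Rlimit}.
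\end{proof}

\subsection{Plateaus and shocks}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts 1--3]
Let $\theta=\lambda$ in parts 1 and 3, and $\theta=\rho_+$ in part 2.
For $x\in\R$ put
\[
y=\lfloor\xi t\rfloor,\qquad n=\lceil f_\theta(\xi)t-xt^{1/2}\rceil,\qquad z=(n+y,n).
\]
By \eqref{inversion} and \eqref{lastexit},
\begin{equation}\label{union}
\{\zeta_t^\theta>x\}=\{R^*(z)>t\}\cup\{U^*(z)>t\}.
\end{equation}
For every $\vartheta\in(0,1)$ we have
\begin{equation}\label{linear}
\chi_\vartheta\big(\ell_\vartheta(z)-t\big)=-(\vartheta-\theta)(1-\xi-\vartheta-\theta)\,t-xt^{1/2}+O(1).
\end{equation}

In part 1 we have $\lambda+\rho_+<1$.
Write $z=Tc_\lambda+k_0(1,1)$, so that $T=y/v_\lambda$ and $k_0/t\to\chi_\lambda(v_\lambda-\xi)/v_\lambda>0$.
Lemma~\ref{lemma:transport}, \eqref{Rlimit}, \eqref{linear} and the Brownian scaling of $W$ give
\begin{equation}\label{Rstar}
\chi_\lambda t^{-1/2}\big(R^*(z)-t\big)\to Z_--x.
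\end{equation}
Since $\xi<\xi_-$, there is a $\vartheta$ with $\max\{\lambda,\rho_+\}<\vartheta<1-\xi-\lambda$.
With this $\vartheta$, \eqref{crude} and \eqref{linear} yield $U^*(z)\le(1-c)t+O_\P(t^{1/2})$.
Hence the second event in \eqref{union} is negligible, and part 1 follows.

In part 2 necessarily $\rho_+>0$.
Write $z=Tc_{\rho_+}+k_0(1,0)$, so that $T=n/\rho_+^2$ and $k_0/t\to(1-\rho_+)(\xi-v_{\rho_+})/\rho_+>0$.
Lemma~\ref{lemma:transport} gives
\begin{equation}\label{Ustar}
\chi_{\rho_+}t^{-1/2}\big(U^*(z)-t\big)\to Z_+-x.
\end{equation}
Since $\xi>\max\{\xi_+,0\}$, there is a $\vartheta$ with $1-\xi-\rho_+<\vartheta<\min\{\rho_+,\lambda_0\}$.
Then \eqref{crude}, \eqref{linear} and the moment bound of Proposition~\ref{prop:R} yield $R^*(z)\le(1-c)t+O_\P(t^{1/2})$.
This proves part 2.

At a shock with $\xi>0$ we have $f_\lambda(\xi)=f_{\rho_+}(\xi)$, $v_{\rho_+}<\xi<v_\lambda$ and $\lambda+\rho_+<1$.
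So \eqref{Rstar} and \eqref{Ustar} hold for the same $z$, and they hold jointly by \eqref{Rlimit}.
This gives the first statement of part 3.
For the second statement, $\tau(z)=R_n$ and we apply the last assertion of Proposition~\ref{prop:R}.
\end{proof}

\section{Asymptotics on the KPZ scale}\label{s:kpz}

In this section $\rho_+\le\theta\le\lambda$ and $\theta>0$.
In particular $\theta<1/2$ and $\lambda+\rho_+<1$.
Fix $u,x\in\R$ and put
\[
n=\lceil\chi_\theta t-\theta y_u-\chi_\theta^{2/3}t^{1/3}x\rceil,\qquad z=(n+y_u,n).
\]
Then $\ell_\theta(z)=t-x(t/\chi_\theta)^{1/3}+O(1)$, and the coordinates \eqref{coordinates} of $z$ tend to $(u,1)$.
By \eqref{inversion},
\begin{equation}\label{kpzinversion}
\{H_t^\theta(u)>x\}=\big\{(\chi_\theta/t)^{1/3}(\tau(z)-\ell_\theta(z))>x+o(1)\big\}.
\end{equation}
For $d\in\{(1,1),(1,0)\}$ let $S^d_k=\tau(kd)-k\ell_\theta(d)$.
Then \eqref{lastexit} reads
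\begin{equation}\label{variational}
\tau(z)-\ell_\theta(z)=\max_d\max_{k\ge0}\big\{S^d_k+\ol L_\theta(kd,z)\big\}.
\end{equation}

\subsection{Localization and decoupling}

\begin{lemma}\label{lemma:localization}
For every $\varepsilon>0$ there is an $M$ such that, for all large $t$, the maximum in \eqref{variational} is attained at some $k<Mt^{2/3}$ with probability at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
Let $I_j=[jt^{2/3},(j+1)t^{2/3})\cap\Z$.
We first show that for $j\ge0$ and $h\in\R$,
\begin{equation}\label{block}
\P\Big(\max_{k\in I_j}\ol L_\theta(kd,z)>ht^{1/3}\Big)\le Ce^{-h-cj}.
\end{equation}
We may assume that $kd\le z$ for some $k\in I_j$.
Let $p=\lfloor jt^{2/3}d-tc_\theta\rfloor$.
For $k\in I_j$ we have $kd-p=tc_\theta+O(t^{2/3})$, uniformly in $j$.
The Tracy--Widom law is unbounded from above, so Theorem~\ref{thm:known}(3) gives $\P(\ol L_\theta(p,kd)\ge0)\ge c_0>0$ for large $t$.

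On the event in \eqref{block}, let $k^*$ be the largest $k\in I_j$ with $\ol L_\theta(kd,z)>ht^{1/3}$.
The event $\{k^*=k\}$ depends only on the weights at points $q\ge kd$ with $q\ne kd$.
It is therefore independent of $L(p,kd)$.
Concatenating paths, we get
\[
c_0\,\P\Big(\max_{k\in I_j}\ol L_\theta(kd,z)>ht^{1/3}\Big)\le\P\big(\ol L_\theta(p,z)>ht^{1/3}\big).
\]
Since $|D_\theta(z-p)|\ge(j|D_\theta(d)|-C)t^{2/3}$ and $D_\theta(d)\ne0$, \eqref{block} follows from \eqref{mgf}.

Next, $\|\max_{k\le m}S_k^d\|_4\le Cm^{1/2}$ for both directions.
On the diagonal this follows from Proposition~\ref{prop:R} and $\theta\le\lambda$.
On the axis it follows from $\theta\ge\rho_+$.
With $h=-cj/2$ in \eqref{block} we obtain, for $j\ge1$,
\[
\P\Big(\max_{k\in I_j}\{S_k^d+\ol L_\theta(kd,z)\}>-\frac{cj}4t^{1/3}\Big)\le Ce^{-cj/2}+Cj^{-2}.
\]
The sum over $j\ge M$ is $O(1/M)$.
The term $k=0$ of \eqref{variational} is $O_\P(t^{1/3})$, which completes the proof.
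\end{proof}

Let $\cL_t'$ be defined as $\cL_t$, but from the transposed weights $e_{(j,i)}$.
Put
\[
\Sigma_t=t^{-1/3}\big(\ol R_{\lfloor t^{2/3}\,\cdot\rfloor},\ol U_{\lfloor t^{2/3}\,\cdot\rfloor}\big).
\]

\begin{lemma}\label{lemma:decoupling}
The triple $(\Sigma_t,\cL_t,\cL_t')$, with the landscapes restricted to times $s\ge0$, converges to a triple with independent components.
\end{lemma}

\begin{proof}
Each component converges, by \eqref{Rlimit} and Theorem~\ref{thm:known}(3).
Let $(\Sigma,\cL,\cL')$ be a subsequential limit.

Call $(a,s;a',s')$ short if $0<s<s'<s(1-\theta)^2/\theta^2$.
For a short quadruple and large $t$, the rectangle spanned by $p_t(a,s)$ and $p_t(a',s')$ lies strictly below the diagonal, at a distance of order $t$ from the origin.
Its transpose lies strictly above the diagonal.
On a compact interval, $\Sigma_t$ depends only on the weights within distance $O(t^{2/3})$ of the origin.

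Hence $\Sigma$, the values of $\cL$ at short quadruples and the values of $\cL'$ at short quadruples are three independent families.
By metric composition, the short values determine a landscape at all positive times.
By continuity they determine it for $s=0$ as well.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 4]
Restrict \eqref{variational} to $k<Mt^{2/3}$.
The points $(k,k)$ and $(k,0)$ have time coordinate $s=O(t^{-1/3})$ in \eqref{coordinates}.
Their space coordinates are, respectively,
\begin{equation}\label{space}
a=-\frac{v_\theta k}{2\chi_\theta^{4/3}t^{2/3}}\qquad\text{and}\qquad a=\frac{\theta^2k}{2\chi_\theta^{4/3}t^{2/3}}.
\end{equation}
By Theorem~\ref{thm:known}(3), $(\chi_\theta/t)^{1/3}\ol L_\theta(kd,z)$ converges to $\cL(a,0;u,1)$ as a process in $a$.

If $\theta=\lambda$, then $S^{(1,1)}=\ol R$.
Since $\chi_\theta^{2/3}\sigma_\theta^2\cdot2\chi_\theta^{4/3}/v_\theta=2$, it follows from \eqref{Rlimit} and \eqref{space} that $(\chi_\theta/t)^{1/3}S_k^{(1,1)}$ converges to $\sqrt2\,W(-a)$.
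If $\theta=\rho_+$, then $S^{(1,0)}=\ol U$, and the same computation gives the limit $\sqrt2\,B_+(a)$.

If $\theta<\lambda$, then $S_k^{(1,1)}=\ol R_k-\gamma k$ with $\gamma>0$.
The terms with $k\ge t^{1/2}$ tend to $-\infty$ on the scale $t^{1/3}$.
For $k<t^{1/2}$ we have $S_k^{(1,1)}\le O_\P(t^{1/4})$ and $a\to0$.
So the diagonal contributes $\ol L_\theta(\mathbf0,z)+o_\P(t^{1/3})$.
The same holds for the axis if $\theta>\rho_+$.

By Lemma~\ref{lemma:decoupling}, the restricted maximum multiplied by $(\chi_\theta/t)^{1/3}$ converges to the supremum in \eqref{kpzlimit} over a compact interval of $a$.
This interval increases to $\R$ as $M\to\infty$, and Lemma~\ref{lemma:localization} removes the restriction.
The argument applies jointly to finitely many pairs $(u,x)$, and the limit does not depend on $x$.
Now \eqref{kpzinversion} proves \eqref{kpzlimit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:step}]
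Here $\lambda=\rc$ and $W=\beta B_0$, so the marginal limits are cases of Theorem~\ref{thm:main}.
The current $N'$ is obtained from $N$ by transposing the weights, which leaves $R$ unchanged.
Hence the leading random term in \eqref{Rstar} is the same for $N$ and $N'$, and part 1 follows.
The joint convergence in part 2 follows from the preceding proof applied to both $\cL_t$ and $\cL_t'$.

The variables $\h_\beta$ and $\h_\beta'$ are square integrable, see Subsection~\ref{ss:beta}.
Given $B_0$, they are independent with the same law, so their covariance is $\Var\E(\h_\beta\mid B_0)$.
This is positive because $\beta>0$ and
\[
\E(\h_\beta\mid B_0)\ge\sqrt2\,\beta B_0(1)+\E\A(1)-1
\]
is unbounded.
\end{proof}

\section{Cut points and the diffusion constant}\label{s:cut}

\subsection{Cut points}

For integers $a<i<b$, let $J_{a,b}$ be the maximal $w$-weight of a path from $\mathbf a$ to $\mathbf b$ with no other vertex on the diagonal.
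Put
\[
\Delta_{a,i,b}=J_{a,b}-(G_{a,i}-w_{\mathbf i})-G_{i,b}.
\]
This is a function of the weights in $[a,b]^2$, and it does not depend on $w_{\mathbf i}$.
We call $i$ a \emph{cut point} if $w_{\mathbf i}>\Delta_{a,i,b}$ for all $a<i<b$.
An excursion from the diagonal around a cut point can be improved by passing through it.
Therefore, if $i$ is a cut point,
\begin{equation}\label{additive}
G_{a,b}=G_{a,i}+G_{i,b}\qquad\text{for all }a\le i\le b.
\end{equation}

\begin{lemma}\label{lemma:cut}
The probability that $\{1,\dots,n\}$ contains no cut point is at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
\emph{Step 1: One excursion.}
Let $\varepsilon=(\mu-4)/4$, which is positive by \eqref{mu}.
For small $\delta>0$, Theorem~\ref{thm:known}(1) on $[\frac12-\delta,\frac12+\delta]$ gives
\[
\E e^{2\delta L(\mathbf0,\mathbf n)}\le e^{2\delta(4+\varepsilon)n}.
\]
Choose $n_0$ with $\E G_{0,n_0}>(\mu-\varepsilon)n_0$.
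Then $\E e^{-2\delta G_{0,n_0}}\le e^{-2\delta(\mu-\varepsilon)n_0}$ for small $\delta$.
Superadditivity over independent blocks of length $n_0$ yields, for all $n\ge0$,
\[
\E e^{-2\delta G_{0,n}}\le Ce^{-2\delta(\mu-\varepsilon)n}.
\]
We have $\Delta_{a,i,b}\le L(\mathbf a,\mathbf b)-G_{a,i-1}-G_{i,b-1}$, and the last two terms are independent.
By the Cauchy--Schwarz inequality, $\E e^{\delta\Delta_{a,i,b}}\le Ce^{-2\delta\varepsilon(b-a)}$.
Hence for all $K\ge0$,
\begin{equation}\label{Deltatail}
\P(\Delta_{a,i,b}>K)\le C_0e^{-c_0(K+b-a)}.
\end{equation}

\emph{Step 2: Covering.}
Fix $K$ and put $p=e^{-rK}$.
Call $i\in\{1,\dots,n\}$ heavy if $w_{\mathbf i}>K$.
Call $(a,i,b)$ bad if $i$ is heavy and $\Delta_{a,i,b}>K$.
These two conditions are independent, so a triple is bad with probability at most $pC_0e^{-c_0(K+b-a)}$.

Outside an event of probability $e^{-pn/8}$ there are at least $pn/2$ heavy sites.
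If none of them is a cut point, then each is the middle of a bad triple.
Choose one such triple for each heavy site.
A minimal subcover of the intervals $[a,b]$ splits into two families of pairwise disjoint intervals.
One of these families satisfies $\sum(b-a+1)\ge pn/4$.

Triples with disjoint intervals are bad independently.
With $\gamma=c_0/2$, the probability that such a family exists is thus at most
\[
e^{-\gamma pn/4}\prod_{(a,i,b)}\Big(1+e^{\gamma(b-a+1)}\,\P\big((a,i,b)\text{ is bad}\big)\Big)
\le\exp\big(-\gamma pn/4+C_1pne^{-c_0K}\big),
\]
where $C_1$ does not depend on $K$.
It remains to choose $K$ with $C_1e^{-c_0K}\le\gamma/8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diag}]
Put $X_i^{(0)}=0$, and for $k\ge1$
\[
X_i^{(k)}=G_{i-k,i}-G_{i-k,i-1},\qquad Y_{i,k}=X_i^{(k)}-X_i^{(k-1)}.
\]
The variable $Y_{i,k}$ is a function of the weights in the square $[i-k,i]^2$ without its lower left corner, and $|Y_{i,k}|$ is at most their sum.
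By \eqref{additive} it vanishes if $[i-k+1,i-1]$ contains a cut point.
Lemma~\ref{lemma:cut} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Ybound}
\|Y_{i,k}\|_4\le Ce^{-ck}.
\end{equation}

Let $X_i=\sum_kY_{i,k}$, which is a stationary sequence.
Since $G_{l,n}=\sum_{i=l+1}^nX_i^{(i-l)}$,
\begin{equation}\label{Q}
\Big|G_{l,n}-\sum_{i=l+1}^nX_i\Big|\le Q_l:=\sum_{i>l}\ \sum_{k>i-l}|Y_{i,k}|.
\end{equation}
The $Q_l$ are identically distributed and belong to $L^4$.
This proves $\E X_i=\mu$ and the second bound in \eqref{diagbounds}.

For fixed $k$, the $Y_{i,k}$ with $i$ in one residue class modulo $k$ are independent.
Doob's inequality in each class gives
\begin{equation}\label{Ymax}
\Big\|\max_{j\le n}\Big|\sum_{i=1}^j(Y_{i,k}-\E Y_{i,k})\Big|\Big\|_4\le Cke^{-ck}n^{1/2}.
\end{equation}
Summing over $k$ proves the first bound in \eqref{diagbounds}.

The variables $Y_{0,k}$ and $Y_{j,l}$ are independent if $|j|>k+l$.
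By \eqref{Ybound} and \eqref{Q}, the limit $\sigma_*^2$ therefore exists, and we have the absolutely convergent series
\begin{equation}\label{series}
\mu=\sum_{k\ge1}\E Y_{0,k},\qquad\sigma_*^2=\sum_{k,l\ge1}\ \sum_{|j|\le k+l}\Cov(Y_{0,k},Y_{j,l}).
\end{equation}

For fixed $K$, the sequence $(X_i^{(K)})_i$ is stationary and $K$-dependent, so it satisfies Donsker's theorem.
Its limiting variance is the part $k,l\le K$ of the second series in \eqref{series}.
By \eqref{Ymax}, the centered partial sums of $X_i-X_i^{(K)}$, divided by $n^{1/2}$, tend to zero as $K\to\infty$, uniformly in $n$.
With \eqref{Q} this proves the convergence to $\sigma_*B_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:beta}}\label{ss:beta}

\emph{Part 1.}
Let $m=1/r$, and let $\pi$ be the almost surely unique maximizing path for $G_{0,n}$, without its first vertex.
The derivative of $G_{0,n}$ with respect to $e_p$ is $0$ off $\pi$, $m$ at the diagonal vertices of $\pi$ and $1$ at its other vertices.
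For a mean one exponential $e$ and a Lipschitz function $g$,
\begin{equation}\label{laguerre}
\Cov(g(e),e)=\E\big(eg'(e)\big),\qquad\Var g(e)\le\E\big(eg'(e)^2\big).
\end{equation}
The identity is integration by parts.
The inequality is the Poincar\'e inequality of the Laguerre operator, whose spectral gap is $1$.

The off-diagonal weight of $\pi$ is at most $L(\mathbf0,\mathbf n)$, which has mean at most $4n$ by Theorem~\ref{thm:known}(1).
Thus
\[
(n\Var G_{0,n})^{1/2}\ge\Cov\Big(G_{0,n},\sum_{i=1}^ne_{\mathbf i}\Big)=\E\sum_{\mathbf i\in\pi}w_{\mathbf i}\ge\E G_{0,n}-4n.
\]
It follows that $\sigma_*\ge\mu-4=v_\rc^2/\chi_\rc$, that is, $\beta\ge v_\rc^{3/2}$.

In the other direction, tensorizing the inequality in \eqref{laguerre} gives
\[
\Var G_{0,n}\le\E G_{0,n}+(m-1)\,\E\sum_{\mathbf i\in\pi}w_{\mathbf i}\le\E G_{0,n}+m(m-1)n.
\]
Hence $\sigma_*^2\le\mu+m(m-1)$, whereas $\sigma_\rc^2=\mu\sqrt{\mu(\mu-4)}$.
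By superadditivity, $\mu\ge\E G_{0,1}=m+\frac32$.

Let $m\ge6$.
Then $\mu\ge7.5$, so $\mu(\mu-4)\ge(\mu-2.4)^2$, and
\[
\sigma_\rc^2-\mu\ge\mu(\mu-3.4)\ge(m+1.5)(m-1.9)=m^2-0.4m-2.85>m(m-1).
\]
Therefore $\sigma_*<\sigma_\rc$, that is, $\beta<1$.

\medskip\noindent\emph{Part 2.}
Since $\mu\ge1/r$, we have $\rc\to0$ as $r\to0$, and part 1 gives $\beta\to1$.

Regard the $Y_{i,k}$ as fixed functions of the weights $w$, and write $\E_r$ for the expectation at rate $r$.
Fix $r_0\in(0,1)$.
If $g$ depends on the diagonal weights only through those in a finite set $I$, then
\[
\E_rg=\E_{r_0}\Big(g\prod_{i\in I}\frac r{r_0}e^{-(r-r_0)w_{\mathbf i}}\Big).
\]
For complex $r$ near $r_0$, each factor has $L^2$ norm $|r|\,(r_0(2\operatorname{Re}r-r_0))^{-1/2}$.
Given $\delta>0$, this is at most $e^\delta$ in a small disc around $r_0$.
In that disc the right-hand side is holomorphic and bounded by $e^{\delta|I|}\|g\|_2$, with the norm taken at $r_0$.

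The variable $Y_{i,k}$ involves $k$ diagonal weights.
If $\delta$ is smaller than the constant $c$ in \eqref{Ybound} at $r_0$, both series in \eqref{series} converge uniformly in the disc.
For real $r$ they represent $\mu$ and $\sigma_*^2$.
Since $\mu>4$, it follows that $\beta^2$ is real analytic on $(0,1)$.
It is less than $1$ on $(0,1/6]$, so the zeros of $\beta^2-1$ have no accumulation point in $[0,1)$.

\medskip\noindent\emph{Part 3.}
The process $\A$ is stationary, and $\max_{[0,1]}\A$ has an exponentially decaying upper tail~\cite{CQR13}.
Hence $\sup_{a\ge0}\{\A(a)-a^2/2\}$ is square integrable.
So is $\sup_{a\ge0}\{\sqrt2\,bB_0(a)-a^2/2\}$.
The variable $\h_b$ lies between $\A(0)$ and the sum of these two, so it is square integrable.

The function $b\mapsto\E\h_b$ is convex, being the mean of a supremum of affine functions.
Let $a^*$ be the smallest maximizer of $\A(a)-a^2$ on $[0,\infty)$, and let $b>0$.
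Given $\A$, the expression in \eqref{defFb} at $a^*$ has mean $\h_0$.
With positive conditional probability its value at $a^*+1$ is larger than its value at $a^*$.
Thus $\E\h_b>\E\h_0$ for every $b>0$.
A convex function on $[0,\infty)$ with this property is strictly increasing.
\qed

\end{document}
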